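\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{prob*}{Problem}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\inv}{^{-1}}
\newcommand{\se}{\subseteq}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Iso}{Iso}

\title[Steinhaus's problem for other lattices]{Steinhaus's problem for other lattices:\\ the planar case and the generic case}
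\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Steinhaus set for a lattice meets every isometric copy of that lattice in exactly one point. Jackson and Mauldin constructed one for the square lattice and asked about other lattices.

We answer their question in the plane: a Steinhaus set exists unless the lattice corresponds to a primitive integral form of discriminant $4^a\Delta'$ with $a\geq 1$ and $\Delta'\equiv 5 \pmod 8$. We also prove that almost every lattice, in every dimension, has a Steinhaus set.
\end{abstract}
\maketitle

\section{Introduction}

Let $L$ be a lattice in $\RR^d$. A subset $S\se\RR^d$ is called a \textbf{Steinhaus set} for $L$ if it meets $gL$ in exactly one point for every isometry $g$ of $\RR^d$. In other words, $S$ is a fundamental domain for all rotated and reflected copies of $L$ at once. No regularity is required of $S$.

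Steinhaus asked in the 1950s whether $\ZZ^2$ has such a set, see~\cite{Sierpinski}. Variants where the lattice is replaced by $\ZZ\times\{0\}$ or by $\QQ^2$ were solved by Komj\'ath~\cite{Komjath92,Komjath99} and extended to higher dimensions by Schmerl~\cite{Schmerl}. The original question was answered positively by Jackson and Mauldin~\cite{JM02}. Their proof is tailored to the square lattice, and they raised the following problem (see~\cite{JM02} and the survey~\cite{JM03}).

\begin{prob*}[Jackson--Mauldin]
Which lattices have a Steinhaus set?
\end{prob*}

It is known that $\ZZ^d$ has none when $d\geq 4$, see~\cite{JM03}. There is no \emph{measurable} Steinhaus set for $\ZZ^3$~\cite{KW}, nor for any integral lattice of rank at least three~\cite{Chan-Mauldin}. To our knowledge, the square lattice has so far been the only lattice of rank at least two, up to similarity, that was known to have a Steinhaus set. Our first result shows that existence is the rule:

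\begin{thm}\label{thm:generic}
Let $L<\RR^d$ be a lattice with basis $e_1,\ldots,e_d$. Suppose that one of the following holds:
\begin{enumerate}[(i)]
\item the numbers $\langle e_i,e_j\rangle$ with $i\leq j$ are linearly independent over $\QQ$;
\item the basis is orthogonal and the numbers $\langle e_i,e_i\rangle$ are linearly independent over $\QQ$.
\end{enumerate}
Then $L$ has a Steinhaus set. In particular, almost every lattice in $\RR^d$ has one.
\end{thm}

At the other extreme, call a planar lattice \textbf{rational} if its quadratic form is proportional to an integral form $Ax^2+Bxy+Cy^2$. We take $A,B,C$ coprime; the \textbf{discriminant} $\Delta=B^2-4AC$ then depends only on the similarity class of the lattice. The next example shows that the Jackson--Mauldin theorem does not extend to all rational lattices.

\begin{exam}
Let $L=\ZZ\times\sqrt3\,\ZZ$, of discriminant $-12$. It has index two in the hexagonal lattice $H$, so a Steinhaus set for $L$ would contain exactly two points of $H$. However, $H$ is the union of $L$ and of its images under the two rotations of order three. These two points would therefore lie in a common isometric copy of $L$. Thus $L$ has no Steinhaus set.
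\end{exam}

We say that a planar lattice is \textbf{exceptional} if it is rational and its discriminant can be written
\[
\Delta=4^a\Delta' \kern3mm\text{with}\kern3mm a\geq 1 \kern3mm\text{and}\kern3mm \Delta'\equiv 5\pmod 8.
\]
Our main result solves the problem in dimension two:

\begin{thm}\label{thm:plane}
A lattice in the plane has a Steinhaus set if and only if it is not exceptional.
\end{thm}

Computing discriminants, we deduce for instance:

\begin{cor}
Every finite index subgroup of $\ZZ^2$ has a Steinhaus set, and so does the hexagonal lattice.

The rectangular lattice $\ZZ\times\lambda\ZZ$ has a Steinhaus set unless $\lambda^2=m/n$ with $m,n$ coprime and $mn$ of the form $4^b(8k+3)$, in which case it has none.
\end{cor}

The method comes from work on Ulam's problem about actions of Lie groups on countable sets. Following Thomas~\cite{Thomas}, Conversano and Monod~\cite[\S3]{CM} identify $\CC$ with a field of Puiseux series. They adapt the identification to a given subgroup, and they separate that subgroup from a congruence subgroup by observing that the countable residue field still sees all algebraic numbers.

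The same observation applies to distances: two points that are congruent modulo the maximal ideal are never at a lattice distance from each other. One residue field is not sufficient here, because every isometry has to be reduced. We therefore use a tower of countable fields, each contained in the Puiseux series over the previous one. This reduces the construction of Steinhaus sets to an extension property of \emph{finite} sets (Theorem~\ref{thm:reduction}), in any dimension. The reduction replaces both the transfinite induction and the analysis of four-bar linkages in~\cite{JM02}. We do not use the theorem of Jackson and Mauldin, and we recover it as a special case.

Some further debts should be recorded. Transcendence bases have long been used to colour Euclidean spaces, notably by Schmerl~\cite{Schmerl}. A sequence of Puiseux embeddings, defined by infinitesimal perturbations like ours and well-behaved at each given number from some point on, appears in the recent solution of Ulam's problem by Monod and Thom~\cite{MT}. Finally, we follow~\cite{JM02} in treating rational lattices one rational plane at a time, by means of partial solutions that can be perturbed.

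\section{Preliminaries}\label{sec:prelim}

Fix a lattice $L<\RR^d$ and write $V=\QQ L$. We choose a countable algebraically closed subfield $K\se\CC$ containing the coordinates of all points of $L$.

We extend the scalar product \emph{bilinearly} to $\CC^d$ and set $q(x)=\langle x,x\rangle$. For a field $k$ containing $K$, we denote by $\Iso(k)$ the group of maps $x\mapsto\rho x+t$, where $t\in k^d$ and $\rho$ is an orthogonal matrix over $k$. The set
\[
D=\{q(v) : v\in L,\ v\neq 0\}
\]
is contained in $K$ and does not contain $0$. A subset of $k^d$ is called \textbf{separated} if it contains no pair $x,y$ with $q(x-y)\in D$.

A separated set has at most one point in each copy $gL$. Therefore, if $S\se\CC^d$ is separated and meets $gL$ for all $g\in\Iso(\CC)$, then $S\cap\RR^d$ is a Steinhaus set for $L$.

\medskip

We shall use Hilbert's irreducibility theorem in the language of \textbf{thin} subsets of $V\cong\QQ^d$. The following properties are all that we need, see~\cite[Chap.~3]{Serre}.
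\begin{enumerate}[(T1)]
\item Subsets and finite unions of thin sets are thin. A set that is not Zariski-dense is thin.
\item Let $f$ be a polynomial on $V$ with coefficients in a number field. If $f$ is not the square of a polynomial over $\ol\QQ$, then the set of $v\in V$ for which $f(v)$ is a square in that number field is thin.
\item A coset of a finite index subgroup of $L$ is not thin.
\end{enumerate}

\medskip

A rational planar lattice of discriminant $\Delta$ is similar to an invertible ideal of the order $\sO$ of discriminant $\Delta$ in $E=\QQ(\sqrt\Delta)$, endowed with the norm form. We have $\sO=\ZZ+f\sO_E$, where $\sO_E$ is the ring of integers and $\Delta=f^2\Delta_E$. We refer to~\cite[\S7]{Cox} for these facts. The prime $2$ is inert in $E$ exactly when $\Delta_E\equiv5\pmod 8$. Hence the lattice is exceptional if and only if \emph{$2$ is inert in $E$ and divides $f$}.

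\section{A reduction to finite sets}

A family $\sF$ of finite subsets of $\CC^d$ will be called \textbf{sufficient} if it has the following three properties.
\begin{enumerate}[(S1)]
\item The empty set is in $\sF$, and all members of $\sF$ are separated.
\item For all $F\in\sF$ and $g\in\Iso(\CC)$ there is $v\in L$ with $F\cup\{gv\}\in\sF$.
\item Let $A\se\CC$ be a $K$-subalgebra and $\psi\colon A\to\CC$ a morphism of $K$-algebras. If $F\se A^d$ is finite and $\psi(F)$ is contained in a member of $\sF$, then $F\in\sF$.
\end{enumerate}
Note that $\psi$ is not assumed to be injective on $F$. This section is devoted to the following criterion.

\begin{thm}\label{thm:reduction}
If there is a sufficient family, then $L$ has a Steinhaus set.
\end{thm}

The proof rests on a description of $\CC$ by germs of sequences in countable fields.

\begin{lem}\label{lem:tower}
There are countable algebraically closed fields $k_n\supseteq K$ for $n\in\NN$, together with
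\begin{enumerate}[(i)]
\item $K$-subalgebras $A_n\se k_{n+1}$ and $K$-morphisms $\psi_n\colon A_n\to k_n$,
\item finite sets $I_n$ of $K$-morphisms $\iota\colon k_n\to A_n$ with $\psi_n\circ\iota=\mathrm{id}$,
\item an embedding of $K$-algebras $\CC\to\prod_n k_n\big/\bigoplus_n k_n$, written $x\mapsto(x_n)$,
\end{enumerate}
with the following property. For every finite tuple $x$ of complex numbers and every large enough $n$, there is $\iota\in I_n$ with $x_{n+1}=\iota(x_n)$.
\end{lem}

\begin{proof}
The field $k_n$ will be an algebraic closure of $K(t_w : w\in\{0,1\}^n)$, where the $t_w$ are algebraically independent over $K$. This defines $k_0$.

Given $k_n$, consider the field $\bigcup_{m\geq1}k_n((\epsilon^{1/m}))$ of Puiseux series, which is algebraically closed. Since $k_n[[\epsilon]]$ is uncountable, it contains elements $u_{w'}$, indexed by $w'\in\{0,1\}^{n+1}$, that are algebraically independent over the countable field $k_n(\epsilon)$. We set
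\[
t_{wi}=t_w+\epsilon\,u_{wi}\kern5mm (w\in\{0,1\}^n,\ i\in\{0,1\}).
\]
These series are algebraically independent over $K$. Let $k_{n+1}$ be the algebraic closure, within the Puiseux field, of the field that they generate over $K$. Let $A_n\se k_{n+1}$ consist of the series of non-negative valuation, and let $\psi_n$ be the constant term. Thus $\psi_n(t_{wi})=t_w$.

For $W\se\{0,1\}^n$, write $k_W$ for the algebraic closure of $K(t_w:w\in W)$ in $k_n$. Suppose that deleting the last letter maps a set $W'\se\{0,1\}^{n+1}$ bijectively onto $W$. We claim that \emph{$k_{W'}\se A_n$ and that $\psi_n$ restricts to an isomorphism $k_{W'}\to k_W$.}

Indeed, $\psi_n$ maps the polynomial ring $K[t_{w'}:w'\in W']$ isomorphically onto $K[t_w:w\in W]$. The valuation therefore vanishes on all non-zero elements of the former ring. It is thus trivial on its field of fractions, and hence on the algebraic extension $k_{W'}$. It follows that $\psi_n$ embeds the field $k_{W'}$ into $k_n$. The image is an algebraic closure of $K(t_w:w\in W)$, as claimed.

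We define $I_n$ to be the set of the inverses of these isomorphisms for $W=\{0,1\}^n$. It is finite because there are finitely many choices for $W'$.

\smallskip

It remains to construct the embedding. Given a finite set $\Sigma\se\{0,1\}^\NN$, let $\Sigma|n$ be the set of prefixes of length $n$ of its elements. Let $\Omega_\Sigma\se\prod_n k_n/\bigoplus_n k_n$ be the ring of germs of sequences $(x_n)$ that satisfy
\[
x_n\in k_{\Sigma|n}\kern3mm\text{and}\kern3mm\psi_n(x_{n+1})=x_n\kern3mm\text{for all large } n.
\]
As soon as $n$ is large enough to distinguish the elements of $\Sigma$, the claim shows that $\psi_n\colon k_{\Sigma|(n+1)}\to k_{\Sigma|n}$ is an isomorphism. Therefore $\Omega_\Sigma$ is isomorphic to $k_{\Sigma|n}$ for such $n$. It is thus an algebraically closed field, and the germs $\wh\beta=(t_{\beta|n})_n$ with $\beta\in\Sigma$ form a transcendence basis over $K$.

The directed union $\Omega$ of all $\Omega_\Sigma$ is an algebraically closed field of transcendence degree $2^{\aleph_0}$ over $K$. By Steinitz's theorem, there is a $K$-isomorphism $\CC\cong\Omega$. This is our embedding.

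Finally, any finite tuple $x$ lies in some $\Omega_\Sigma$. For large $n$, the set $\Sigma|(n+1)$ is contained in a set $W'$ that is mapped bijectively onto $\{0,1\}^n$. The corresponding $\iota\in I_n$ sends $x_n$ to $x_{n+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Let $\sF$ be a sufficient family. We fix an arbitrary $K$-embedding of each countable field $k_n$ into $\CC$; this serves only to give a meaning to $F\in\sF$ for $F\se k_n^d$.

The \textbf{lifts} of a point or of an isometry defined over $k_n$ are its images under the maps $\iota\in I_n$. There are finitely many of them. Since the groups $\Iso(k_m)$ are countable, we can choose a sequence $(m_n,h_n)$ with $m_n\leq n$ that runs through all pairs $(m,h)$ with $h\in\Iso(k_m)$.

We construct inductively finite sets $F_n\se k_n^d$ in $\sF$ such that:
\begin{enumerate}[(a)]
\item $F_n$ contains all lifts of the points of $F_{n-1}$;
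\item $F_n$ meets $hL$ whenever $h\in\Iso(k_n)$ is obtained from $h_n$ by $n-m_n$ successive lifts.
\end{enumerate}
Start with the set of all lifts of points of $F_{n-1}$, or with the empty set if $n=0$. This set is finite and $\psi_{n-1}$ maps it to $F_{n-1}$. It is therefore in $\sF$ by~(S3). Condition~(b) concerns finitely many isometries, so that it can be met by finitely many applications of~(S2). The new points lie in $k_n^d$.

Now define
\[
S=\big\{x\in\CC^d : x_n\in F_n\text{ for all large } n\big\}.
\]
Suppose that $x,y\in S$ satisfy $q(x-y)=\delta\in D$. Since $\delta\in K$, we have $q(x_n-y_n)=\delta$ for all large $n$, contradicting~(S1). Thus $S$ is separated.

Consider any $g\in\Iso(\CC)$ and apply Lemma~\ref{lem:tower} to the tuple of its coefficients. There is $m$ such that, for all $j\geq m$, we have $g_j\in\Iso(k_j)$ and $g_{j+1}$ is a lift of $g_j$. Choose $n$ with $(m_n,h_n)=(m,g_m)$. By~(b), there is $v\in L$ with $g_nv\in F_n$. Since $v$ has coordinates in $K$, each $g_{j+1}v$ with $j\geq n$ is a lift of $g_jv$. Now~(a) shows $g_jv\in F_j$ for all $j\geq n$, which means $gv\in S$.

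As noted in Section~\ref{sec:prelim}, it follows that $S\cap\RR^d$ is a Steinhaus set.
\end{proof}

\section{Generic lattices and the irrational planar case}\label{sec:irr}

Choose a basis $\theta_1,\ldots,\theta_r$ of the $\QQ$-span of $q(V)$ in $\RR$. We can then write
\[
q=\theta_1q_1+\cdots+\theta_rq_r,
\]
where the $q_i$ are linearly independent quadratic forms with rational values on $V$. We shall work under the following hypothesis:
\begin{itemize}
\item[$(*)$] there is a basis $\ell_1,\ldots,\ell_d$ of linear forms on $V\otimes\ol\QQ$ such that every $\ell_j^2$ is a $\ol\QQ$-linear combination of the $q_i$.
\end{itemize}
A \textbf{sign change} is a linear map $\sigma$ with $\ell_j\circ\sigma=\pm\ell_j$ for each $j$. We denote by $\Gamma$ the group of those sign changes that preserve both $q$ and $V$.

\begin{prop}\label{prop:irr}
Assume~$(*)$. If there are at most two distinct lattices $\sigma L$ with $\sigma\in\Gamma$, then $L$ has a Steinhaus set.
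\end{prop}

We first determine how much of $L$ can be ruled out by a single point.

\begin{lem}\label{lem:thin}
Assume~$(*)$ and let $y\in\CC^d$. Up to a thin set,
\[
T=\{v\in L : q(v-y)\in D\}
\]
is contained in the union of the sets $y+\sigma L$ with $\sigma\in\Gamma$.
\end{lem}

\begin{proof}
We can suppose that $T$ is not thin. In particular, it spans $V$ affinely. The affine function $v\mapsto q(v-y)-q(v)$ takes its values in $\bigoplus_i\QQ\theta_i$ on $T$, and hence on all of $V$. Therefore
\[
q(v-y)=\sum_i\theta_i\big(q_i(v)+a_i(v)\big)
\]
for some affine functions $a_i\colon V\to\QQ$.

For each $v\in T$, choose $w(v)\in L$ with $q(w(v))=q(v-y)$. Comparing the coefficients of $\theta_i$ gives $q_i(w(v))=q_i(v)+a_i(v)$. Taking the linear combinations provided by~$(*)$, we obtain affine functions $b_j$ with
\[
\ell_j(w(v))^2=\ell_j(v)^2+b_j(v)\kern5mm(v\in T).
\]
All $\ell_j$ and $b_j$ are defined over one number field. By~(T2), the polynomial $\ell_j^2+b_j$ is a square, necessarily of the form $(\ell_j-c_j)^2$. Let $c$ be the point with $\ell_j(c)=c_j$ for all $j$. Then $T$ is the finite union of the sets
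\[
T_\sigma=\{v\in T : w(v)=\sigma(v-c)\},
\]
where $\sigma$ ranges over all sign changes.

Suppose that $T_\sigma$ is not thin, hence Zariski-dense. The identity $q(v-y)=q(\sigma(v-c))$ then holds for all $v\in\CC^d$. Its quadratic part shows that $\sigma$ preserves $q$, and then its linear part shows $y=c$. Moreover, the differences of elements of $T_\sigma$ span $V$ and are sent into $L$ by $\sigma$. Thus $\sigma\in\Gamma$. Since $\sigma$ is an involution, we conclude $T_\sigma\se y+\sigma L$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:irr}]
In view of Theorem~\ref{thm:reduction}, it is enough to check that the family of all finite separated sets is sufficient. Condition~(S1) is clear. Condition~(S3) holds because $q(x-y)\in D$ implies $q(\psi(x)-\psi(y))=q(x-y)$.

For~(S2), we can assume that $g$ is the identity and that the separated set $F$ does not meet $L$. Let $L$ and $L'$ be the lattices of the form $\sigma L$, where possibly $L'=L$. They have the same covolume, so that we can define
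\[
m=[L:L\cap L']=[L+L':L']=[L+L':L].
\]
Let $y\in F$. The set $y+L$ does not meet $L$. The set $y+L'$ meets $L$ only if $y\in L+L'$, and it then meets $L$ in one coset of $L\cap L'$.

The points of $F$ in $L+L'$ lie in distinct non-trivial cosets of $L$, because $F$ is separated and avoids $L$. There are thus at most $m-1$ of them. It follows that some coset of $L\cap L'$ in $L$ avoids $y+L'$ for all $y\in F$. By Lemma~\ref{lem:thin} and~(T1), the set $F\cup\{v\}$ is separated for all $v$ in this coset outside a thin set. Such a point $v$ exists by~(T3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Let $\ell_1,\ldots,\ell_d$ be the basis dual to $e_1,\ldots,e_d$. In case~(i) the forms $q_i$ span all products $\ell_j\ell_k$, and in case~(ii) they span the squares $\ell_j^2$. Thus~$(*)$ holds in both cases. Every sign change preserves $L$, so Proposition~\ref{prop:irr} applies.

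The Gram matrices that fail~(i) lie in a countable union of hyperplanes, whence the last statement.
\end{proof}

\begin{cor}\label{cor:irr}
Every planar lattice that is not rational has a Steinhaus set.
\end{cor}

\begin{proof}
Here $r=2$ or $r=3$. If $r=3$, then Theorem~\ref{thm:generic}(i) applies.

Suppose $r=2$. The real span of $q_1,q_2$ contains the positive definite form $q$, so their rational span also contains a positive definite form. After a change of basis we can assume that it is $q_1$. Simultaneous diagonalisation over the real algebraic numbers gives $q_1=\ell_1^2+\ell_2^2$ and $q_2=\lambda_1\ell_1^2+\lambda_2\ell_2^2$, with $\lambda_1\neq\lambda_2$ since the two forms are independent. Hence~$(*)$ holds. There are four sign changes and $-L=L$, so that there are at most two lattices $\sigma L$. We conclude by Proposition~\ref{prop:irr}.
\end{proof}

\section{Rational lattices in the plane}

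We come to the arithmetic part of Theorem~\ref{thm:plane}. Using the notation of Section~\ref{sec:prelim}, we can assume that $V=E$, that $q$ restricts to the norm of $E$, and that $L$ is an invertible ideal of $\sO$.

For a prime $p$, write $E_p=E\otimes\QQ_p$ and let $R_p$ be its maximal order. Invertible ideals are locally principal, so the completion of $L$ has the form
\begin{equation}\label{eq:local}
L_p=\alpha_p\,(\ZZ_p+p^aR_p),\kern5mm\alpha_p\in E_p^\times,
\end{equation}
where $a=a(p)$ is the exponent of $p$ in $f$.

We begin with the obstruction. It is an instance of the summation argument which shows that a cyclic group of even order has no complete mapping, see~\cite{Hall-Paige}.

\begin{prop}\label{prop:obstruction}
An exceptional lattice has no Steinhaus set.
\end{prop}

\begin{proof}
Since $2$ is inert, $R_2=\ZZ_2[\omega]$ for a primitive cube root of unity $\omega$. Moreover $a=a(2)\geq1$. For $i=0,1,2$, choose $z_i\in E$ which is $2$-adically close to $\omega^{2i}$. Then $u_i=z_i/\ol z_i$ has norm one, and we can ensure $u_i\equiv\omega^i$ modulo $2^aR_2$. Each $u_iL$ is a rotated copy of $L$.

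The lattice $\Lambda=\sum_i\sO_Eu_iL$ has $2$-adic completion $\alpha_2R_2$. Therefore the common index of the three lattices $u_iL$ in $\Lambda$ is $2^am$ with $m$ odd. Define $\lambda\colon R_2\to\ZZ/2^a\ZZ$ by $\lambda(x+y\omega)=y$; its kernel is $\ZZ_2+2^aR_2$. The homomorphisms
\[
\lambda_i\colon\Lambda\longrightarrow\ZZ/2^a\ZZ,\kern5mm\lambda_i(z)=\lambda(\omega^{-i}\alpha_2\inv z)
\]
are onto, and $\lambda_i$ vanishes on $u_iL$. We have $\lambda_0+\lambda_1+\lambda_2=0$ because $1+\omega+\omega^2=0$.

Suppose that $S$ is a Steinhaus set. Then $S\cap\Lambda$ is a set of representatives for each quotient $\Lambda/u_iL$. Hence $\lambda_i$ takes every value exactly $m$ times on $S\cap\Lambda$, and
\[
\sum_{z\in S\cap\Lambda}\lambda_i(z)=m\,2^{a-1}(2^a-1)=2^{a-1}\kern3mm\text{in }\ZZ/2^a\ZZ.
\]
Summing over $i$ yields $0=3\cdot2^{a-1}$ in $\ZZ/2^a\ZZ$, which is false.
\end{proof}

In all other cases, we shall produce a supply of partial solutions inside $V$. By an isometry of $V$ we mean an isometry of the plane that preserves $V$.

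\begin{prop}\label{prop:admissible}
Suppose that $L$ is not exceptional. There is a family of finite separated subsets of $V$, called \textbf{admissible}, with the following properties.
\begin{enumerate}[(i)]
\item Singletons are admissible. Subsets of admissible sets, and their images under isometries of $V$, are admissible.
\item If $X$ is admissible and disjoint from $L$, then $L$ contains a coset $C$ of a finite index subgroup such that $X\cup\{v\}$ is admissible for every $v\in C$.
\end{enumerate}
\end{prop}

These sets will be assembled from local data. At split primes, the construction is a variant of the classical digit reversal of van der Corput.

\begin{lem}\label{lem:local}
Suppose that $L$ is not exceptional and let $p$ be a prime. There are an open set $P\se E_p$, a chain of $\ZZ_p$-lattices $L_p=M_0\se M_1\se\cdots$ with union $E_p$, and sets $Z_i\se M_i$ of cardinality $[M_i:M_{i-1}]$ containing $0$, such that:
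\begin{enumerate}[(i)]
\item no element of $P$ has the same norm as an element of $L_p$;
\item if $z\in\{0\}\cup(P\cap M_{i-1})$ and $\delta,\delta'\in Z_i$ are distinct, then $z+\delta-\delta'\in P$.
\end{enumerate}
\end{lem}

\begin{proof}
Dividing by $\alpha_p$ multiplies all norms by the same constant. We can thus assume $\alpha_p=1$ in~\eqref{eq:local}. We take $M_1=R_p$, so that $[M_1:M_0]=p^a$. Since~(i) forces $P\cap M_0=\varnothing$, condition~(ii) for $i=1$ concerns only $z=0$.

\smallskip

Suppose first that $E_p$ is a field. Let $P$ be the set of all elements whose norm is not in $q(L_p)$. It is open since $q(L_p)$ is compact. For $i\geq2$, set $M_i=p^{1-i}R_p$ and let $Z_i$ be any set of representatives of $M_i/M_{i-1}$ containing $0$. Then $z+\delta-\delta'$ lies outside $R_p$. Its norm is therefore not integral, and~(ii) holds.

We still need $Z_1$. If $a=0$, take $Z_1=\{0\}$. Otherwise $p$ is ramified, or it is inert and odd. In either case, there is $w\in R_p$ such that $(u,w)$ is a $\ZZ_p$-basis of $R_p$ for every $u$ of norm one. Indeed, in the ramified case a uniformiser will do, and in the inert case we take a unit whose norm is not a square modulo $p$. Set
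\[
Z_1=\{jw : 0\leq j<p^a\}.
\]
If a non-zero multiple $jw$ has the same norm as an element of $L_p$, then it belongs to $uL_p=\ZZ_pu+p^aR_p$ for some $u$ of norm one. This forces $p^a\mid j$. Hence the non-zero differences of elements of $Z_1$ are in $P$.

\smallskip

Suppose now that $p$ splits. Then $E_p=\QQ_p\times\QQ_p$ with norm $q(x,y)=xy$, and $L_p$ consists of the $(x,y)\in\ZZ_p^2$ with $x\equiv y$ modulo $p^a$. Let $\nu$ be the $p$-adic valuation. For $(x,y)\in L_p$, either $\nu(x)=\nu(y)$ or both are at least $a$. Thus $\nu(xy)$ is non-negative, and it is even or at least $2a$. Therefore~(i) holds for the open set $P$ of all $(x,y)$ with $xy\neq0$ such that
\[
\nu(xy)<0,\kern5mm\text{or}\kern5mm\nu(x)\text{ is even, }\nu(y)\text{ is odd and }\nu(xy)<2a.
\]
For $m\in\ZZ$ we define
\[
\delta_m=(p^m,p^{m^*}),\kern5mm\text{where}\kern5mm
m^*=\begin{cases}-1-m&\text{if $m$ is odd,}\\ 2a-1-m&\text{if $m$ is even.}\end{cases}
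\]
The map $m\mapsto m^*$ is a permutation of $\ZZ$ that exchanges parities, and $\delta_m\in P$.

We claim the following. \emph{Let $e$ be a $p$-adic unit and $z=(x,y)\in P\cup\{0\}$. If $\nu(x)>m$ or $\nu(y)>m^*$, then $z+e\delta_m\in P$.}

The involution $(x,y)\mapsto(py,x/p)$ preserves $P$ and permutes the $\delta_m$. It therefore suffices to treat the case $\nu(x)>m$, in which the first coordinate of $z+e\delta_m$ has valuation $m$. We distinguish three cases.
\begin{itemize}
\item If $\nu(y)>m^*$, then $z+e\delta_m$ has the same valuations as $\delta_m$ and lies in $P$.
\item The case $\nu(y)=m^*$ does not occur. For odd $m$, we would have $\nu(xy)\geq0$ with $\nu(y)$ even. For even $m$, we would have $\nu(xy)\geq2a$. Both contradict $z\in P$.
\item If $\nu(y)<m^*$, then the valuations of $z+e\delta_m$ are $m$ and $\nu(y)$. For odd $m$, their sum is negative. For even $m$ and odd $\nu(y)$, their sum is less than $2a$. For even $m$ and even $\nu(y)$, the assumption $z\in P$ gives $m+\nu(y)<\nu(xy)<0$.
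\end{itemize}
This proves the claim.

Let $Z_1\se\ZZ_p^2$ be the set of all sums $\sum_{j=0}^{a-1}e_j\delta_{2j}$ with integers $0\leq e_j<p$. Consider two different choices of digits, and let $j\leq j'$ be the first and last places where they differ. The difference of the two sums has valuations $2j$ and $2a-1-2j'$, so it lies in $P$. In particular $|Z_1|=p^a$.

The remaining lattices will have the form $p^{-k}\ZZ_p\times p^{-l}\ZZ_p$ with $k,l\geq0$, where we increase $k$ and $l$ by one alternately. When $k$ is increased to $k+1$, let $m=-k-1$; then $m^*\geq0$. When $l$ is increased to $l+1$, define $m$ by $m^*=-l-1$; then $m\geq0$. In both cases $\delta_m$ belongs to the new lattice $M_i$, and we set $Z_i=\{e\delta_m:0\leq e<p\}$. Condition~(ii) is given by the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:admissible}]
We add an index $p$ to the data of Lemma~\ref{lem:local}. Fix a sequence $p_1,p_2,\ldots$ in which every prime occurs infinitely often. Let $\Lambda_j<V$ be the lattice whose completion at each $p$ is $M_{p,i}$, where $i$ is the number of occurrences of $p$ among $p_1,\ldots,p_j$. These lattices increase from $\Lambda_0=L$ and their union is $V$.

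A \textbf{frame of rank $j$} is a set $\Phi\se\Lambda_j$ of cardinality $[\Lambda_j:L]$ with the following property: for any distinct $x,x'\in\Phi$, there is $p\in\{p_1,\ldots,p_j\}$ with $x-x'\in P_p$. For instance, $\{0\}$ is a frame of rank zero. Frames are separated by Lemma~\ref{lem:local}(i).

We claim that every frame $\Phi$ of rank $j$ is contained in a frame of rank $j+1$. Write $p=p_{j+1}$ and let $M_{p,i}$ be the completion of $\Lambda_{j+1}$ at $p$. By the Chinese remainder theorem, we can choose for each $\delta\in Z_{p,i}$ an element $\wt\delta\in\Lambda_{j+1}$ that is as close as we wish to $\delta$ at $p$, and to $0$ at the other primes among $p_1,\ldots,p_j$. We take $\wt0=0$.

Consider two distinct pairs $(x,\delta)$ and $(x',\delta')$ in $\Phi\times Z_{p,i}$, and the difference
\[
(x+\wt\delta)-(x'+\wt{\delta'}).
\]
If $x-x'\in P_{p'}$ for some prime $p'\neq p$ among $p_1,\ldots,p_j$, then this difference is still in the open set $P_{p'}$, provided the approximations are good enough. Otherwise $x-x'\in\{0\}\cup(P_p\cap M_{p,i-1})$. In that case $x-x'+\delta-\delta'$ lies in $P_p$: this is clear if $\delta=\delta'$, and it follows from Lemma~\ref{lem:local}(ii) if not. Again, the approximate difference is then in $P_p$ too.

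There are only finitely many pairs, so one choice of approximations works for all. The points $x+\wt\delta$ are then distinct and their number is $[\Lambda_{j+1}:L]$. They form the desired frame.

\smallskip

We declare $X\se V$ admissible if $\gamma X$ is contained in a frame for some isometry $\gamma$ of $V$. Property~(i) is immediate.

For~(ii), suppose $\gamma X\se\Phi$. The set $\gamma L$ is a coset of a lattice $L'<V$ isometric to $L$. By the claim, we can assume that the rank $j$ of $\Phi$ is so large that $\gamma L\se\Lambda_j$. Being separated, $\Phi$ maps injectively to $\Lambda_j/L'$. This map is bijective because $[\Lambda_j:L']=[\Lambda_j:L]$. Hence $\Phi$ contains a point $z\in\gamma L$, and $z\notin\gamma X$ since $X$ avoids $L$.

Let $N$ be a high power of $p_1\cdots p_j$. Since the sets $P_p$ are open, $\Phi$ remains a frame when $z$ is replaced by any point of $z+NL'$. We can therefore take $C=\gamma\inv(z+NL')$.
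\end{proof}

It remains to pass from the rational plane $V$ to $\CC^2$. We call \textbf{block} any set of the form $gV$ with $g\in\Iso(\CC)$.

\begin{lem}\label{lem:blocks}
\leavevmode
\begin{enumerate}[(i)]
\item Two blocks with two common points are equal.
\item Let $x,y\in\CC^2$ and $v\in V$ satisfy $q(y-x)=q(v)\neq0$. There is $g\in\Iso(\CC)$ with $g0=x$ and $gv=y$ whose coefficients lie in the $K$-algebra generated by the coordinates of $x$ and $y$.
\item If $y\in\CC^2$ is not in $V$, then $\{v\in V:q(v-y)\in\QQ\}$ is contained in a line.
\end{enumerate}
\end{lem}

\begin{proof}
Let $J$ be the matrix of the quarter turn. Multiplication by $\sqrt\Delta$ on $V$ is given by a scalar multiple $J'$ of $J$, and $V$ is one-dimensional over the field $\QQ[J']$. Every complex orthogonal matrix conjugates $J'$ to $\pm J'$. A block containing distinct points $x,y$ must therefore be $x+\QQ[J'](y-x)$, proving~(i).

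For~(ii), take $gz=x+(s+tJ)z$ with
\[
s=\langle v,y-x\rangle/q(v)\kern3mm\text{and}\kern3mm t=\langle Jv,y-x\rangle/q(v).
\]
Since $(v,Jv)$ is an orthogonal basis, we have $gv=y$ and $s^2+t^2=1$.

In~(iii), the condition says that the affine function $v\mapsto q(y)-2\langle v,y\rangle$ takes a rational value. If this happens at three non-collinear points, then $\langle V,y\rangle\se\QQ$. That implies $y\in V$, because the scalar product is rational and non-degenerate on $V$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:plane}]
After Corollary~\ref{cor:irr} and Proposition~\ref{prop:obstruction}, we are left with a rational lattice $L$ that is not exceptional. Let $\sF$ be the family of all finite sets $F\se\CC^2$ such that $g\inv F\cap V$ is admissible for every $g\in\Iso(\CC)$. By Proposition~\ref{prop:admissible}(i), the condition for $g$ depends only on the block $gV$, and it holds whenever that block contains at most one point of $F$. By Theorem~\ref{thm:reduction}, it suffices to prove that $\sF$ is sufficient.

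If $x,y\in F$ satisfy $q(y-x)\in D$, then Lemma~\ref{lem:blocks}(ii) provides $g$ such that $g\inv F\cap V$ is not separated. This establishes~(S1).

For~(S2), we can assume that $g$ is the identity and that $F\in\sF$ avoids $L$. Apply Proposition~\ref{prop:admissible}(ii) to $X=F\cap V$. The resulting coset $C$ is not covered by finitely many lines. By Lemma~\ref{lem:blocks}(iii), there is $v\in C$ such that $q(v-y)\notin\QQ$ for all $y\in F\setminus V$. We check that $F\cup\{v\}\in\sF$. The block $V$ is taken care of by the choice of $C$, and nothing changes for the blocks that do not contain $v$. Consider finally a block containing both $v$ and some $y\in F$. Then $q(v-y)$ is rational and hence $y\in V$. By Lemma~\ref{lem:blocks}(i), that block is $V$.

For~(S3), let $F\se A^2$ be finite with $\psi(F)\se F_0$ and $F_0\in\sF$. Consider a block containing distinct points $x,y\in F$. By Lemma~\ref{lem:blocks}(i) and~(ii), we can write it as $gV$ where $g$ has coefficients in $A$. Then $\psi(g)\in\Iso(\CC)$, and $\psi(gz)=\psi(g)z$ for all $z\in V$ since $V\se K^2$. It follows that
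\[
g\inv F\cap V\ \se\ \psi(g)\inv F_0\cap V.
\]
The right hand side is admissible, and hence so is the left hand side. Thus $F\in\sF$.
\end{proof}

In dimension three and higher, our results leave the problem open for the lattices not covered by Proposition~\ref{prop:irr}. Theorem~\ref{thm:reduction} is still available for them, but we have no analogue of Lemma~\ref{lem:local} for ternary forms. In particular, we do not know whether $\ZZ^3$ has a Steinhaus set; Goldstein and Mauldin~\cite{GM} give heuristic reasons to expect that it does not.

\end{document}
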